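\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\into}{\hookrightarrow}

\begin{document}
\title{Sharp constants for Lipschitz embeddings of random sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal large-scale Lipschitz constant for embedding one random sequence into an independent copy. For uniform sequences on $k$ symbols, an increasing embedding with $\phi(i')-\phi(i)\le\lambda(i'-i)+D$ exists for some $D$ exactly when $\lambda>k$. For the maximal gap $M$ in the problem of Grimmett, Liggett and Richthammer, we show that $M=3$ is impossible and that $M=200$ suffices. We also prove that independent Poisson processes on the line with intensities $\alpha\ge\beta$ are roughly isometric with multiplicative constant $M$ exactly when $M>\alpha/\beta$. The existence statements follow from a version of the general theorem of Basu and Sly in which the tail exponent may be any number greater than $1$. The exponent $1$ is not enough.
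\end{abstract}

\section{Introduction}

Grimmett, Liggett and Richthammer~\cite{GLR} asked whether one fair binary sequence can be embedded into an independent one with gaps at most $M$, and proved that this is impossible for $M=2$. Like Winkler's scheduling and compatible sequence problems, this is a question about oriented percolation in which all the randomness sits on the two axes; see~\cite{Grimmett}. Basu and Sly~\cite{BS} and G\'acs~\cite{GacsEmb} showed that an embedding exists when $M$ is large, and \cite{BS} reports a third solution by Sidoravicius. Neither paper gives a value of $M$. Our first theorem strengthens their result by identifying the best Lipschitz constant on large scales, for every size of alphabet.

\begin{maintheorem}\label{t:sharp}
Let $k\ge2$, and let $\{X_i\}_{i\in\Z}$ and $\{Y_i\}_{i\in\Z}$ be independent i.i.d.\ sequences, uniform on $k$ symbols. For every $\lambda>k$ there is a constant $D$ such that almost surely some strictly increasing $\phi:\Z\to\Z$ satisfies
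\[
X_i=Y_{\phi(i)},\qquad \phi(i')-\phi(i)\le\lambda(i'-i)+D\qquad\text{for all }i<i'.
\]
If $\lambda\le k$, then almost surely there is no such $\phi$ for any $D$.
\end{maintheorem}

For $k=2$, call $\phi$ an \emph{$M$-embedding} if $X_i=Y_{\phi(i)}$ and $1\le\phi(i+1)-\phi(i)\le M$ for all $i$.

\begin{maintheorem}\label{t:explicit}
For independent fair binary sequences, almost surely there is a $200$-embedding and there is no $3$-embedding.
\end{maintheorem}

The least admissible $M$ therefore lies between $4$ and $200$. We do not determine it. To our knowledge no explicit upper bound, and no lower bound beyond that of~\cite{GLR}, was known.

We turn to rough isometries. A map $T$ between metric spaces is an \emph{$(M,D,C)$-rough isometry} if
\[
M^{-1}\operatorname{dist}(x,x')-D\le \operatorname{dist}(Tx,Tx')\le M\operatorname{dist}(x,x')+D
\]
for all $x,x'$, and every point of the target is within distance $C$ of the image. Following work of Peled~\cite{Peled} on a conjecture of Szegedy, Basu and Sly~\cite{BS} proved that two independent Poisson processes on the line are roughly isometric for some constants. We find the possible values of $M$.

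\begin{maintheorem}\label{t:poisson}
Consider independent Poisson processes on $\mathbb R$ with intensities $\alpha\ge\beta>0$. If $M>\alpha/\beta$, there are $D,C$ such that almost surely there is a weakly increasing $(M,D,C)$-rough isometry between them. If $1\le M\le\alpha/\beta$, then almost surely there is no $(M,D,C)$-rough isometry, monotone or not, for any $D,C$.
\end{maintheorem}

In particular, for equal intensities every $M>1$ is possible. We also get an explicit form of a theorem of G\'acs~\cite{GacsComp}. Two binary sequences indexed by $\mathbb N$ are \emph{compatible} if zeros can be deleted from each so that the resulting sequences never have a $1$ in the same position.

\begin{maintheorem}\label{t:compatible}
If $q\le10^{-50}$, two independent i.i.d.\ $\mathrm{Ber}(q)$ sequences are compatible with positive probability.
\end{maintheorem}

\paragraph{Related work.}
The method of~\cite{BS} was extended to clairvoyant scheduling in~\cite{BSS}, a problem first solved in~\cite{GacsWalks}, and to random fields in~\cite{BSSfields}, in both cases with unspecified large constants. Rough isometries of random subsets of products of trees are studied in~\cite{LYZ}, and bi-Lipschitz bijections between finite random sets in~\cite{BBTZ}. Our tail condition is analogous to the condition of a finite moment of order greater than $1$ that Hil\'ario, S\'a, Sanchis and Teixeira~\cite{HSST} found for percolation on a randomly stretched lattice. In that model the edges are independent given the environment.

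\subsection{General Theorem}

Let $\X=(X_1,X_2,\dots)$ and $\Y=(Y_1,Y_2,\dots)$ be independent i.i.d.\ sequences of \emph{letters}, taken from two arbitrary probability spaces. Let $\cO\subseteq\cR$ be measurable sets of pairs of letters, and let $R\ge1$ be an integer. The \emph{cell} $(i,i')$ is the square $[i-1,i]\times[i'-1,i']$, and it is labelled by the pair $(X_i,Y_{i'})$. For finite words $u,v$ of lengths $a,b$, we write $u\times v$ for the rectangle $[0,a]\times[0,b]$ labelled in the same way.

\begin{definition}
A \emph{path} is a sequence of lattice points joined by steps of two kinds:
\begin{enumerate}
\item a step $(1,1)$ across a cell whose label is in $\cR$;
\item a step $(R,R+1)$ or $(R+1,R)$ across a rectangle all of whose cells have labels in $\cO$.
\end{enumerate}
We write $u\into v$ if a path crosses $u\times v$ from $(0,0)$ to $(a,b)$, and $\X\into\Y$ if there is an infinite path from the origin.
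\end{definition}

As in~\cite{BS}, the \emph{embedding probabilities} of letters are $S^\X(x)=\P((x,Y_1)\in\cR)$ and $S^\Y(y)=\P((X_1,y)\in\cR)$.

\begin{maintheorem}[General Theorem]\label{t:general}
\leavevmode
\begin{enumerate}
\item[(a)] For every $m>1$ and $R\ge1$ there is $\eps_*>0$ with the following property. If $\P((X_1,Y_1)\notin\cO)\le\eps_*$ and
\begin{equation}\label{e:tail}
\P(S^\X(X_1)\le p)\le\eps_*p^m,\qquad \P(S^\Y(Y_1)\le p)\le\eps_*p^m\qquad(0<p\le\tfrac12),
\end{equation}
then $\P(\X\into\Y)\ge\frac14$.
\item[(b)] For $m=1$, any $R\ge1$ and any $\eps_*>0$, these hypotheses do not imply $\P(\X\into\Y)>0$.
\item[(c)] If $R=1$, $\cO=G^\X\times G^\Y$, and both $\E[S^\X(X_1)^{-6};X_1\notin G^\X]$ and $\E[S^\Y(Y_1)^{-6};Y_1\notin G^\Y]$ are at most $2^{-165}$, then $\P(\X\into\Y)\ge\frac14$.
\end{enumerate}
\end{maintheorem}

Part (a) contains the general theorem of~\cite{BS}: take $\cO$ to be the set of pairs of their good symbols, and $R$ to be their $R_0$. Their proof uses the tail exponent $60001$, a wide range of allowed slopes, countable alphabets with a tail condition, and a product set $\cO$. We need none of these. Theorem~\ref{t:sharp} uses the freedom to choose $\cO$, and Theorems~\ref{t:sharp} and~\ref{t:poisson} both use slopes and exponents close to $1$.

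\subsection{Proof Outline}

We group letters into independent blocks and show that the blocks satisfy the same estimates as the letters, with a smaller error probability. Three ideas come from~\cite{BS}: blocks are cut in the middle of a run of good letters, a bad letter is measured by the chance that a random partner fits it, and this chance is improved by trying many positions. Three others come from G\'acs~\cite{GacsWalks,GacsEmb}: exceptional pairs of good letters are treated as traps, corners are required to be clean only with constant probability, and a block is declared bad if it is too likely to form a trap.

The main change concerns long bad blocks. In~\cite{BS} such a block is matched with a single block of the other sequence, which is made affordable by compressing it by a factor larger than the tail exponent. We match it with a whole word of blocks, and end it with a good run long enough to reach a block boundary of the other sequence. No compression is then needed. The induction follows one moment of the \emph{difficulty} of a letter, which is the length of its partner divided by the probability of finding one. A block has about $K$ places for a very difficult letter, and the choice of position divides the difficulty by nearly $K$. The moment of order $m$ is thus multiplied by roughly $K^{1-m}$, which explains the condition $m>1$.

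\subsubsection{Parameters}

Numbers $m>1$ and $\Lambda\ge2$ are fixed throughout the induction. Each level has an error probability $\eps\in(0,1)$ and integer parameters $r\ge3$ and $H\ge1$. Its length scales are
\[
W=50H\lceil\log(1/\eps)\rceil,\qquad d=20rW,\qquad B=120rd,\qquad K=6rB,
\]
so that $K=720000\,r^3H\lceil\log(1/\eps)\rceil$. We require
\begin{align}
3\Lambda K(40r/H)^m&\le1,\label{e:A}\\
12\Lambda rK^2(32r)^m\eps&\le1,\label{e:B}\\
96\Lambda^5(8H)^mK^4\eps^3&\le1.\label{e:C}
\end{align}
From \eqref{e:B} we get $4^mrK\eps\le1/K<10^{-7}$, which we use without comment.

\subsection{Organization of the paper}

Section~\ref{s:app} deduces Theorems~\ref{t:sharp}--\ref{t:compatible} from parts (a) and (c) of Theorem~\ref{t:general}, and proves part (b). Section~\ref{s:prelim} constructs the blocks. Section~\ref{s:rec} states the inductive step and derives parts (a) and (c) from it. The inductive step is proved in Sections~\ref{s:tail} and~\ref{s:good}.

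\section{Applications to Lipschitz Embeddings, Rough Isometries and Compatible Sequences}\label{s:app}

\subsection{Lipschitz Embeddings}

\subsubsection{Subsequences of a random word}

The \emph{greedy embedding} is given by $T_0=0$ and $T_i=\min\{t>T_{i-1}:Y_t=X_i\}$. Its increments are i.i.d.\ geometric with mean $k$. Every increasing embedding with $\phi(0)=0$ has $\phi(i)\ge T_i$ for $i\ge0$.

\begin{lemma}\label{l:subseq}
Fix a rational $\gamma>k$, and let $n\to\infty$ with $N=\gamma n$ an integer. Let $S$ be the proportion of words of length $n$ that are subsequences of $Y_1\cdots Y_N$. There is $m=m(k,\gamma)>1$ such that
\[
\sup_{0<p\le1/2}p^{-m}\,\P(S\le p)\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
List the $k$ symbols in order of their first appearance in $Y$ after time $T_{i-1}$, and let $\rho_i$ be the rank of $X_i$ in this list. For almost every $Y$, the map $(X_1,\dots,X_n)\mapsto(\rho_1,\dots,\rho_n)$ is a bijection onto $\{1,\dots,k\}^n$. So $S$ is the proportion of rank vectors for which $T_n\le N$. The vector $(1,\dots,1)$ shows that $S\ge k^{-n}$.

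For a fixed rank vector and random $Y$, the increments $T_i-T_{i-1}$ are independent. The $i$th has the law of the time $\tau_{\rho_i}$ needed to see $\rho_i$ distinct symbols. For $0\le\theta\le\log k$ put $v=k(1-e^{-\theta})$ and
\[
a_\rho=\frac1{\E e^{\theta\tau_\rho}}=\prod_{i=0}^{\rho-1}\Big(1-\frac v{k-i}\Big)_+,\qquad Z=\frac1k\sum_{\rho=1}^ka_\rho .
\]
We claim that
\begin{equation}\label{e:Z}
Z\ge e^{-k\theta}.
\end{equation}
Keeping $v$ fixed, let $Z_l$ be the expression for $Z$ with $k$ replaced by $l$. We show by induction that $Z_l\ge(1-v/l)_+^l$, which for $l=k$ is \eqref{e:Z}. There is equality for $l=1$. For $l\ge2$, convexity of $x\mapsto x_+^{l-1}$ gives
\[
Z_l=\Big(1-\frac vl\Big)_+\Big(\frac1l+\frac{l-1}lZ_{l-1}\Big)
\ge\Big(1-\frac vl\Big)_+\Big(\frac1l+\frac{l-1}l\Big(1-\frac v{l-1}\Big)_+^{l-1}\Big)\ge\Big(1-\frac vl\Big)_+^l .
\]

Let $Q(\rho)=a_\rho/(kZ)$ and $I(\theta)=\sum_\rho Q(\rho)\log(kQ(\rho))$. The function $I$ is continuous, with $I(0)=0$ and $I(\log k)=\log k$. Let $A_\theta$ be the set of rank vectors in which each $\rho\ge2$ occurs $\lfloor nQ(\rho)\rfloor$ times. By Stirling's formula, $k^{-n}|A_\theta|=e^{-nI(\theta)+o(n)}$ uniformly in $\theta$. Since $a_1$ is the largest of the $a_\rho$, each vector in $A_\theta$ satisfies
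\[
\sum_{i=1}^n\log a_{\rho_i}\ge n\sum_\rho Q(\rho)\log a_\rho=n(I(\theta)+\log Z)\ge n(I(\theta)-k\theta).
\]
By Markov's inequality, each such vector has
\begin{equation}\label{e:fail}
\P(T_n>N)\le\exp\big(-n[I(\theta)+\theta(\gamma-k)]\big).
\end{equation}

Write $p=e^{-bn}$. We may assume that $b\le\log k$. For some $c>0$ we have $\E(1-S)=\P(\mathrm{Bin}(N,1/k)<n)\le e^{-4cn}$. Hence, if $b\le c$,
\[
\P(S\le p)\le\P(S\le\tfrac12)\le2e^{-4cn}\le2e^{-2cn}p^2 .
\]
Now suppose that $b>c$. Choose $\theta_0>0$ with $I<c/2$ on $[0,\theta_0]$, and put $\eta=\frac12\min\{c,\theta_0(\gamma-k)\}$. Take $\theta$ with $I(\theta)=b-\eta$; then $\theta>\theta_0$. For large $n$, uniformly in $b$, we have $k^{-n}|A_\theta|\ge2p$. So if $S\le p$, at least half of the vectors in $A_\theta$ have $T_n>N$. By \eqref{e:fail},
\[
\P(S\le p)\le2e^{-n(b+\eta)}=2e^{-\eta n}p .
\]
As $p\ge k^{-n}$, any $m\in(1,2]$ with $(m-1)\log k\le\eta/2$ has the required property.
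\end{proof}

\subsubsection{The large-scale constant}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
The centred random walk $T_i-ki$ is almost surely unbounded above. This rules out $\lambda\le k$ when $\phi(0)=0$, and by translation it does so for each of the countably many values of $\phi(0)$.

Let $\lambda>k$. Choose $R$ so large that $\gamma=(R+1)(kR+1)/R^2$ satisfies $(1+1/R)\gamma\le\lambda$. Let $J$ be a large integer. An $\X$-letter consists of $R$ consecutive pieces of $X$, each of length $RJ$. A $\Y$-letter consists of $R+1$ consecutive pieces of $Y$, each of length $(kR+1)J$. The letters thus have lengths $n=R^2J$ and $N=\gamma n$. Put $(x,y)\in\cR$ if $x$ is a subsequence of $y$, and $(x,y)\in\cO$ if every piece of $x$ is a subsequence of every piece of $y$.

By the law of large numbers, $\P((X_1,Y_1)\notin\cO)\to0$ as $J\to\infty$. For every $x$ we have $S^\X(x)=\P(\mathrm{Bin}(N,1/k)\ge n)$, which exceeds $\frac12$ for large $J$. Lemma~\ref{l:subseq} gives the other half of \eqref{e:tail}, with $m$ independent of $J$. So $\P(\X\into\Y)>0$ for large $J$.

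A step of the second kind involves at least as many $Y$-pieces as $X$-pieces. Hence every step matches a stretch $u$ of $X$ with a stretch $v$ of $Y$ such that $u$ is a subsequence of $v$, $|v|\le\lambda|u|$ and $|u|\le(R+1)n$. Joining these embeddings gives a map on the nonnegative integers with $\phi(0)=0$ and
\[
\phi(i')-\phi(i)\le\lambda(i'-i)+2\lambda(R+1)n .
\]
The same construction on the negative half-lines and the event $X_0=Y_0$ are independent of this one. So with positive probability there is an embedding of $\Z$ with $D=4\lambda(R+1)n$. Its existence is invariant under the joint shift of $X$ and $Y$, and therefore has probability one.
\end{proof}

\subsubsection{Bounds on the maximal gap}

\begin{proof}[Proof of Theorem~\ref{t:explicit}]
\emph{Existence for $M=200$.} An \emph{arch} is read from $Y$ by continuing until both symbols have been seen. Its length is one more than a geometric variable of mean $2$, and its last two symbols differ. Form a $\Y$-letter by reading until four arches are complete or $199$ symbols have been read, whichever comes first. Let $G^\Y$ consist of the letters with four complete arches. Then
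\[
\P(Y_1\notin G^\Y)=\P(\mathrm{Bin}(195,\tfrac12)\le3)=1235976\cdot2^{-195}<2^{-174}.
\]
The $\X$-letters are consecutive pairs of symbols, and all of them belong to $G^\X$.

Say that a word \emph{fits} $y$ if it embeds as a subsequence of $y$ with its last symbol in one of the last two positions. Let $\cR$ be this relation. Every word of length $1$, $2$ or $4$ fits every $y\in G^\Y$, by placing one symbol in each of the last arches. A letter $y\notin G^\Y$ has $S^\Y(y)\ge\frac14$, and it has $S^\Y(y)\ge\frac12$ unless its first $198$ symbols agree. Therefore
\[
\E[S^\Y(Y_1)^{-6};Y_1\notin G^\Y]\le2^6\,2^{-174}+2^{12}\,2^{-197}<2^{-165},
\]
and Theorem~\ref{t:general}(c) applies. An infinite path cuts $X$ into words of length $1$, $2$ or $4$ that fit the successive $\Y$-letters. The resulting gaps, starting from $\phi(0)=0$, are at most $199+1$. We pass to $\Z$ and to probability one as in the previous proof.

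\emph{Nonexistence for $M=3$.} We compare the speeds of a leftmost and a rightmost path, a classical device in oriented percolation~\cite{Durrett}. It is enough to rule out a $3$-embedding $\phi$ with $\phi(0)=0$. Put $p_0=3$. Given $p_n$, let $c_n$ be the largest $c\in\{1,2,3\}$ with $Y_{p_n-c+1}=\dots=Y_{p_n}$, and set
\[
p_{n+1}=\begin{cases}p_n+3&\text{if }X_{n+1}=Y_{p_n},\\ p_n+3-c_n&\text{otherwise.}\end{cases}
\]
By induction $\phi(n+1)\le p_n$. Indeed, in the second case none of the $c_n$ positions ending at $p_n$ carries $X_{n+1}$, so $\phi(n+1)\le p_n-c_n$.

The sequence $p_n$ does not decrease, so neither $X_{n+1}$ nor the symbols of $Y$ beyond $p_n$ have been examined at time $n$. Each case therefore has conditional probability $\frac12$. After a move by $3$, or a move by $2$ from $c_n=1$, the law of $c_{n+1}$ is $(\frac12,\frac14,\frac14)$. After a move by $1$ from $c_n=2$, it is $(\frac12,0,\frac12)$. If there is no move, $c_{n+1}=3$. So $(c_n)$ is a Markov chain with transition matrix
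\[
\begin{pmatrix}1/2&1/4&1/4\\1/2&1/8&3/8\\1/4&1/8&5/8\end{pmatrix}
\]
and stationary law $\frac1{23}(9,4,10)$. Almost surely
\[
\frac{p_n}n\longrightarrow3-\frac12\cdot\frac{9+8+30}{23}=\frac{91}{46}<2 .
\]
This contradicts $\phi(n)\ge T_n$, because $T_n/n\to2$.
\end{proof}

\subsection{Rough Isometry}

\subsubsection{Existence}

Fix $M>1$ and an integer $R$ with $(1+1/R)^2\le M$, and let $n$ be large. In each process, start from the first point $\xi_0>0$ and let $\xi_i$ be the first point after $\xi_{i-1}+n$. The letters are the lengths $\xi_i-\xi_{i-1}$. They are i.i.d.\ of the form $n+E$, where $E$ is exponential with rate equal to the intensity. Put
\[
\cR=\{(x,y):M^{-1}\le x/y\le M\},\qquad\cO=\{(x,y):n\le x,y\le(1+1/R)n\}.
\]
Then $\P((X_1,Y_1)\notin\cO)\to0$ as $n\to\infty$.

Take a letter $x=n+E$ from the process of intensity $\alpha'$, and let $\beta'$ be the other intensity. The possible partners of $x$ fill an interval that starts at $\max\{n,x/M\}$ and has length at least $(M-1)n$. For large $n$, the embedding probability $S$ of $x$ therefore satisfies
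\[
S\ge\tfrac34\exp\big(-\beta'M^{-1}(E-(M-1)n)_+\big).
\]
It follows that for $p\le\frac12$,
\begin{equation}\label{e:poissontail}
\P(S\le p)\le e^{-\alpha'(M-1)n}(4p/3)^{M\alpha'/\beta'}\le e^{-\beta(M-1)n}(4p/3)^{M\beta/\alpha}.
\end{equation}

\begin{lemma}\label{l:RI}
If $\P(\X\into\Y)>0$ for these letters, then for some constants $D,C$ there is almost surely a weakly increasing $(M,D,C)$-rough isometry between the two processes.
\end{lemma}

\begin{proof}
Each step of an infinite path matches a half-open interval of one process with a half-open interval of the other. The ratio of their lengths lies in $[M^{-1},M]$. Every Poisson point in either interval is within $C_0=2(R+1)n$ of its left endpoint; for a step $(1,1)$ it is even within $n$. Send all points of the first interval to the left endpoint of the second. This defines a weakly increasing $(M,MC_0,C_0)$-rough isometry between the half-lines.

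The reflected construction to the left of the origin is independent. With positive probability both constructions succeed and the two gaps containing the origin have length at most $1$. The two maps then combine into a rough isometry with the same $M$ and deterministic $D,C$. By ergodicity under joint translations, such a map exists almost surely.
\end{proof}

\subsubsection{Sharpness}

\begin{proof}[Proof of Theorem~\ref{t:poisson}]
If $M>\alpha/\beta$, then \eqref{e:poissontail} gives \eqref{e:tail} for large $n$, with $m=M\beta/\alpha>1$. Theorem~\ref{t:general}(a) and Lemma~\ref{l:RI} prove the first assertion.

Now let $M\le\alpha/\beta$. Choosing approximate preimages turns a rough isometry into one in the opposite direction with the same $M$. So it suffices to rule out an $(M,D,C)$-rough isometry $T$ from the process of intensity $\alpha$ to that of intensity $\beta$, for fixed integers $D,C$. Let $g_\alpha(L)$ be the largest gap of the first process inside $[-2ML,2ML]$, and $g_\beta(L)$ the largest gap of the second inside $[0,L]$.

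Suppose that $T$ exists, and let $(y,y')\subseteq[0,L]$ be a gap of the second process of length greater than $C$. There are points $x,x'$ with $y-C\le Tx\le y$ and $y'\le Tx'\le y'+C$. For $L$ large enough, depending on $T$, both lie in $[-2ML,2ML]$. Some two neighbouring points between $x$ and $x'$ are sent to opposite sides of the gap. Hence
\begin{equation}\label{e:gaps}
g_\beta(L)\le Mg_\alpha(L)+D+C\qquad\text{for all large }L.
\end{equation}
On the other hand, $\beta g_\beta(L)-\log L$ and $\alpha g_\alpha(L)-\log L$ converge in law to independent shifted Gumbel variables. Since $\beta(g_\beta-Mg_\alpha)\ge\beta g_\beta-\alpha g_\alpha$, the inequality in \eqref{e:gaps} fails with probability bounded away from zero as $L\to\infty$. With positive probability it fails for infinitely many integers $L$. Thus $T$ exists with probability less than one, and by ergodicity with probability zero.
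\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}(b)]
Take $\alpha=M=4$ and $\beta=1$ in the construction above, which allows every $R\ge1$. By \eqref{e:poissontail}, the hypotheses of (a) hold with $m=1$ and any given $\eps_*$ once $n$ is large. By Lemma~\ref{l:RI} and the second assertion of Theorem~\ref{t:poisson}, $\P(\X\into\Y)=0$.
\end{proof}

\subsection{Compatible Sequences}

\begin{proof}[Proof of Theorem~\ref{t:compatible}]
Use the symbols themselves as letters, let $\cR$ contain every pair except $(1,1)$, and put $G^\X=G^\Y=\{0\}$. Both expectations in Theorem~\ref{t:general}(c) equal $q(1-q)^{-6}$, which is less than $2^{-165}$. Given an infinite path, delete one zero from the longer side of each step of the second kind.
\end{proof}

\section{Preliminaries}\label{s:prelim}

\subsection{Definitions}

A \emph{level} consists of the following measurable data:
\begin{itemize}
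\item two probability spaces, of $\X$-letters and of $\Y$-letters;
\item a relation $\into$ between nonempty finite words, such that $u\into v$ and $u'\into v'$ imply $uu'\into vv'$;
\item a division of each space into \emph{good} and \emph{bad} letters;
\item three sets of pairs of good letters, called \emph{traps}, \emph{entrances} and \emph{exits}.
\end{itemize}
A cell is called a trap, an entrance or an exit if its label is one. From now on $X_i$ and $Y_i$ are independent random letters of the level under discussion. Every definition and estimate stated for $\X$ is also meant with the roles of $\X$ and $\Y$ exchanged.

\begin{definition}
The \emph{difficulty} of an $\X$-letter $x$ is
\[
\Delta(x)=\min_{w\ge1}\frac{w}{\P(x\into Y_1\cdots Y_b\text{ for some }1\le b\le w)} .
\]
Let $w(x)$ be the least minimizer and $s(x)$ the corresponding probability, so that $1\le w(x)\le\Delta(x)=w(x)/s(x)$. A bad letter is \emph{easy} if $\Delta(x)\le H$ and \emph{hard} otherwise. A word is \emph{light} if it contains at most one bad letter and no hard letter. Otherwise it is \emph{heavy}.
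\end{definition}

For a point $z=(z_1,z_2)$ of the plane write $t(z)=(z_1+z_2)/2$ and $h(z)=(z_2-z_1)/2$. All distances are in the supremum norm, which in these coordinates is $|t(z)-t(z')|+|h(z)-h(z')|$. A \emph{$\kappa$-curve} is the graph of a $\kappa$-Lipschitz function $h$ of $t$. For $\kappa<1$, both $z_1$ and $z_2$ increase along it.

\subsection{Recursive Construction of Blocks}

Suppose that good letters have positive probability, and condition $X_1,\dots,X_B$ to be good. Call $n\ge K$ \emph{admissible} if $X_{n-B+1},\dots,X_{n+B}$ are good and at least one of the following holds:
\begin{itemize}
\item the word $X_1\cdots X_n$ is light;
\item the last $rK$ letters of $X_1\cdots X_n$ are good.
\end{itemize}
The first \emph{block} is $X_1\cdots X_n$ for the least admissible $n$, which is almost surely finite. We then apply the same rule to $X_{n+1},X_{n+2},\dots$, and so on.

\begin{observation}\label{o:blocks}
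\leavevmode
\begin{enumerate}
\item[(i)] The blocks are i.i.d. The first $B$ letters of a block are independent, each with the law of a letter conditioned to be good. The same holds for the last $B$ letters.
\item[(ii)] A light block has length $n\in[K,K+2B]$. If $n>K$, it has a bad letter at position $n-B$.
\item[(iii)] If a heavy block has its bad letters at $p_1<\dots<p_k$, then $B<p_1\le K+B$, $p_{i+1}-p_i\le rK+B$, and $n=p_k+rK$.
\end{enumerate}
\end{observation}

\begin{proof}
The event that the first block has length $n$ is the intersection of an event depending on $X_1,\dots,X_n$ with the event that $X_{n+1},\dots,X_{n+B}$ are good. So the remaining sequence is independent of the block and has the original conditioned law. Moreover, the cuts depend only on which letters are good, easy and hard, and given this information the good letters are i.i.d. This proves (i).

If a light block has $n>K$, then $n-1$ is not admissible, so $X_{n-B}$ is bad. It is the only bad letter up to position $n+B$, and $K$ is not admissible, so $n-B\le K+B$. This proves (ii).

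For (iii), if $p_1>K+B$ then $K$ is admissible. If $p_{i+1}>p_i+rK+B$ then $p_i+rK$ is admissible. Finally, a heavy block ends with $rK$ good letters, and $p_k+rK$ is admissible.
\end{proof}

The blocks are the letters of the next level. Two words of blocks are related by $\into$ when their underlying words of letters are.

\subsection{Good blocks}

Put $\eps'=\eps/\Lambda$. Let $x_p$ be a bad letter with good neighbours $x_{p-1}$ and $x_{p+1}$. A \emph{gate} for $x_p$ is a word $y_qy_{q+1}\cdots y_{q+b+1}$, with $b\ge1$, such that
\[
(x_{p-1},y_q)\text{ is an exit},\qquad x_p\into y_{q+1}\cdots y_{q+b},\qquad(x_{p+1},y_{q+b+1})\text{ is an entrance}.
\]
A pair $(\mathbf x,\mathbf y)$ of light blocks is \emph{faulty} if at least one of the following holds:
\begin{itemize}
\item the rectangle $\mathbf x\times\mathbf y$ contains two or more traps;
\item one block has a bad letter, and some $W$ consecutive letters of the other block contain no gate for it.
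\end{itemize}
A pair containing a heavy block is never called faulty.

\begin{definition}
A block $\mathbf x$ is \emph{good} if it is light and $\P((\mathbf x,\mathbf Y)\text{ is faulty})\le\eps'^4$, where $\mathbf Y$ is a random $\Y$-block. A pair $(\mathbf x,\mathbf y)$ of good blocks is
\begin{itemize}
\item a \emph{trap} if it is faulty;
\item an \emph{entrance} if the lower left cell of $\mathbf x\times\mathbf y$ is an entrance and the lower left $B\times B$ square contains no trap;
\item an \emph{exit} if the upper right cell of $\mathbf x\times\mathbf y$ is an exit and the upper right $B\times B$ square contains no trap.
\end{itemize}
\end{definition}

This completes the description of the next level.

\section{Recursive estimates}\label{s:rec}

A level \emph{satisfies the estimates with parameters $(r,\eps)$} if the following four statements hold.

\begin{enumerate}
\item[I.] \emph{Tail estimate.} $\E[\Delta(X_1)^m;X_1\text{ is bad}]\le\eps$. In particular, a letter is bad with probability at most $\eps$.
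\item[II.] \emph{Traps are rare.} For every good $x$, the pair $(x,Y_1)$ is a trap with probability at most $\eps^4$.
\item[III.] \emph{Corners are usually clean.} For every good $x$, the pair $(x,Y_1)$ is an entrance with probability at least $\frac45+2\eps$. The same holds for exits.
\item[IV.] \emph{Curves can be followed.} Let $u,v$ be words of good letters. Suppose that the lower left cell of $u\times v$ is an entrance and the upper right cell is an exit. Suppose also that some $(1/r)$-curve joins these two corners and stays at distance greater than $r$ from every trap of $u\times v$. Then $u\into v$.
\end{enumerate}

\begin{theorem}[Recursive Theorem]\label{t:rec}
Suppose that a level satisfies the estimates with parameters $(r,\eps)$, and that \eqref{e:A}--\eqref{e:C} hold. Then the next level satisfies the estimates with parameters $(2r,\eps/\Lambda)$.
\end{theorem}

We first derive the General Theorem from this.

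\begin{proof}[Proof of Theorem~\ref{t:general}(a) and (c)]
\emph{Choice of parameters.} At level $j$ we take $r_j=2^jr_0$ with $r_0=2R+1$, together with $\eps_j=\Lambda^{-j}\eps_0$ and $H_j=\Gamma^jH_0$ for an integer $\Gamma$. If $\eps_0\le1/\Lambda$, then $K_{j+1}\le16\Gamma K_j$. The left sides of \eqref{e:A}--\eqref{e:C} therefore do not increase with $j$, provided that
\begin{equation}\label{e:growth}
16\Gamma(2/\Gamma)^m\le1,\qquad2^{m+1}(16\Gamma)^2\le\Lambda,\qquad\Gamma^m(16\Gamma)^4\le\Lambda^3 .
\end{equation}
For any $m>1$, we can satisfy \eqref{e:growth} by taking first $\Gamma$ and then $\Lambda$ large. Next take $H_0=\lceil\log(1/\eps_0)\rceil^{\nu}$, where $\nu$ is an integer with $\nu(m-1)>1$. The left sides of \eqref{e:A}--\eqref{e:C} at level $0$ then tend to zero with $\eps_0$. So the constraints hold at all levels when $\eps_0$ is small.

For part (c) we take
\[
m=6,\qquad r_0=3,\qquad\Gamma=4,\qquad\Lambda=H_0=2^{19},\qquad\eps_0=2^{-165}.
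\]
These satisfy \eqref{e:growth}, and $K_0=720000\cdot27\cdot115\cdot2^{19}<2^{50.1}$. The base $2$ logarithms of the left sides of \eqref{e:A}, \eqref{e:B} and \eqref{e:C} at level $0$ are at most
\[
1.6+19+50.1+42-114,\qquad5.2+19+100.2+39.6-165,\qquad7+95+132+200.4-495,
\]
respectively, and all three are negative.

\emph{The base case.} Level $0$ consists of the given letters, with the relation defined by paths. Note that $\Delta\le1/S$. The traps are the pairs of good letters that are not in $\cO$, and every pair of good letters is both an entrance and an exit. In part (c) the good letters are those of $G^\X$ and $G^\Y$, and I--III are immediate.

In part (a) we run the induction with an exponent $m'\in(1,m)$. Call $x$ good if $\P((x,Y_1)\notin\cO)\le\eps_0^4$, so that II holds. A letter is bad with probability at most $\eps_*/\eps_0^4$, and \eqref{e:tail} gives
\[
\E[\Delta(X_1)^{m'};X_1\text{ is bad}]\le2^{m'}\eps_*/\eps_0^4+C(m,m')\,\eps_* .
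\]
So I and III hold when $\eps_*$ is small.

It remains to check IV in both parts, with $r=2R+1$. Along the given curve from $(0,0)$ to $(a,b)$, regard $\eta=z_2-z_1$ as a $(1/r)$-Lipschitz function of $\sigma=z_1+z_2$. In these coordinates the steps of a path are $(2,0)$ and $(r,\pm1)$. Put $\sigma_0=0$, and let $\sigma_{l+1}$ be the first time after $\sigma_l$ at which $\eta$ differs from $\eta_l=\eta(\sigma_l)$ by $1$. Then $\sigma_{l+1}-\sigma_l\ge r$, the integer $\eta_l$ has the parity of $l$, and the last $\eta_l$ equals $b-a$.

Let $\sigma_l'$ be the largest integer that is at most $\sigma_l$ and has the parity of $l$. The difference $\sigma'_{l+1}-\sigma'_l$ is odd and at least $r$. So we can go from $(\sigma'_l,\eta_l)$ to $(\sigma'_{l+1},\eta_{l+1})$ by steps $(2,0)$ followed by one step $(r,\pm1)$. From the last of these points we reach the corner by steps $(2,0)$. Each step starts within distance $\frac12$ of the curve, so every cell it uses is within distance $R+\frac12\le r$ of the curve. These cells are not traps, and their labels therefore lie in $\cO\subseteq\cR$. This proves IV.

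\emph{Conclusion.} By Theorem~\ref{t:rec}, the estimates hold at every level. Let $A_j$ be the event that the first $B_j$ letters of level $j$ are good in both sequences. Given $A_0\cap\dots\cap A_{j-1}$, the letters of level $j$ are i.i.d.\ with the law of that level. Since $B_j\eps_j\le1/K_j\le10^{-7}2^{-j}$, this conditioning event has probability at least $\frac34$.

By I--IV, the first $\X$-letter and the first $\Y$-letter of level $j$ are related with conditional probability at least $\frac12$. Indeed, it suffices that their pair be an entrance and an exit and not a trap. So for every $j$, with probability at least $\frac14$, some path from the origin reaches distance $K_0\cdots K_{j-1}$. These events decrease with $j$, and there are only three possible steps. K\"onig's lemma gives an infinite path with probability at least $\frac14$.
\end{proof}

In the rest of the paper we assume the hypotheses of Theorem~\ref{t:rec}. The word ``letter'' refers to the given level, and ``block'' to the next one.

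\section{Tail estimate}\label{s:tail}

We prove I for blocks. To bound the difficulty of a fixed $\X$-block, we read the letters $Y_1,Y_2,\dots$ that make up a sequence of random $\Y$-blocks. These letters are independent, and the first $B$ of them are conditioned to be good. The first event we require will always include that these $B$ letters are good, so the conditioning can only increase its probability. Each later event concerns unconditioned letters read after a stopping time.

\begin{lemma}\label{l:stretch}
Let $u$ be a word of $a\le2rK$ good letters. Let $1\le b\le b^+\le2rK$ with $|a-b|\le(a+b)/r$. For unconditioned letters, with probability at least $\frac12$, the letters $Y_1,\dots,Y_{b^+}$ are good and $u\into Y_1\cdots Y_b$.
\end{lemma}

\begin{proof}
The diagonal of the rectangle is a $(1/r)$-curve. By IV it is enough that the letters be good, that the rectangle contain no trap, and that its two corner cells be an entrance and an exit. By I--III, this fails with probability at most $2rK\eps+(2rK)^2\eps^4+\frac25<\frac12$.
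\end{proof}

The next lemma shows how the last $rK$ letters of a heavy block are used to reach a block boundary of $\Y$.

\begin{lemma}\label{l:finish}
Let $u$ be a word of $rK$ good letters, and let $\sigma\ge B$ be a stopping time for $(Y_i)$. On $\{\sigma<\infty\}$, given $Y_1,\dots,Y_\sigma$, the following has probability at least $\frac12$. For some $b<(r+1)K$, a $\Y$-block ends at position $\sigma+b$ and $u\into Y_{\sigma+1}\cdots Y_{\sigma+b}$.
\end{lemma}

\begin{proof}
Put $b^+=(r+1)K+B$, and suppose that the $b^+$ letters after $\sigma$ are good. The block containing position $\sigma+1$ then ends no later than $\sigma+rK$, since that position is admissible. After it, cuts occur every $K$ letters up to position $\sigma+(r+1)K$. So there is a cut at $\sigma+b$ with $rK\le b<(r+1)K$. Under our supposition, this $b$ is determined by $Y_1,\dots,Y_\sigma$. Apply Lemma~\ref{l:stretch} with these values of $b$ and $b^+$.
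\end{proof}

A bad block is heavy with several bad letters, or heavy with one hard letter, or light. We show that each case contributes at most $\eps'/3$ to the expectation in I.

\subsection{Case 1: several bad letters}

\begin{lemma}\label{l:many}
If a block $\mathbf x$ has $k\ge2$ bad letters $x_{p_1},\dots,x_{p_k}$, then $\Delta(\mathbf x)\le2r\,4^k\prod_i\Delta(x_{p_i})$.
\end{lemma}

\begin{proof}
Write $w_i=w(x_{p_i})$ and $s_i=s(x_{p_i})$, and work from left to right. Match each nonempty run of good letters, except the last, with the same number of $\Y$-letters, using Lemma~\ref{l:stretch} with $b^+=b$. Match $x_{p_i}$ with the shortest possible word of at most $w_i$ of the following letters. Match the last run using Lemma~\ref{l:finish}. By the strong Markov property, all these attempts succeed with probability at least $2^{-k-1}\prod_is_i$.

By Observation~\ref{o:blocks}(iii), the number of $\Y$-letters matched is at most
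\[
(K+B)+(k-1)(rK+B)+\sum_iw_i+(r+1)K .
\]
Every block has at least $K$ letters. So these letters form at most $k(r+3)\prod_iw_i\le2rk\prod_iw_i$ blocks. The lemma follows because $k\le2^{k-1}$.
\end{proof}

There are at most $K(2rK)^{k-1}$ choices for the positions $p_i$. All of them exceed $B$, so the letters there are independent and unconditioned. By I and \eqref{e:B}, Case 1 contributes at most
\[
\sum_{k\ge2}K(2rK)^{k-1}(2r\,4^k)^m\eps^k\le4rK^2(32r)^m\eps^2\le\eps'/3 .
\]

\subsection{Case 2: one hard letter}

\begin{lemma}\label{l:hard}
If the only bad letter $x_p$ of a block $\mathbf x$ is hard, then $\Delta(\mathbf x)\le(40r/H)\,\Delta(x_p)$.
\end{lemma}

\begin{proof}
Write $w=w(x_p)$, $s=s(x_p)$, $a=p-1\ge B$ and $N=\lceil H/(2w)\rceil$. For $0\le l<N$ put $b_l=a+lw$, and define two events:
\begin{itemize}
\item $E_l$ is the event that $Y_1,\dots,Y_{b_l}$ are good and $x_1\cdots x_a\into Y_1\cdots Y_{b_l}$;
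\item $F_l$ is the event that $x_p\into Y_{b_l+1}\cdots Y_{b_l+b}$ for some $1\le b\le w$.
\end{itemize}
Since $b_l-a\le H/2\le a/r$, Lemma~\ref{l:stretch} gives $\P(E_l)\ge\frac12$. The events $F_l$ are independent and have probability $s$, and $F_l$ is independent of $E_l$. Since $x_p$ is hard, $(N-1)s\le Hs/(2w)<\frac12$. By Bonferroni's inequality,
\[
\P\Big(\bigcup_l(E_l\cap F_l)\Big)\ge\frac{Ns}2-\binom N2s^2\ge\frac{Ns}4 .
\]
Let $\sigma=b_l+b$ for the first successful $l$ and the least corresponding $b$. This is a stopping time, and we finish with Lemma~\ref{l:finish}.

The whole attempt succeeds with probability at least $Ns/8$. It matches at most $w+(r+3)K$ letters, hence at most $(r+4)\max\{1,2w/H\}$ blocks. As $N\ge\max\{1,H/(2w)\}$, we obtain
\[
\Delta(\mathbf x)\le\frac{8(r+4)}s\cdot\frac{2w}H\le\frac{40r}H\,\Delta(x_p).\qedhere
\]
\end{proof}

There are $K$ choices for $p$. By I and \eqref{e:A}, Case 2 contributes at most $K(40r/H)^m\eps\le\eps'/3$.

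\subsection{Case 3: light blocks}

\begin{lemma}\label{l:light}
Every light block $\mathbf x$ has $\Delta(\mathbf x)\le8H$.
\end{lemma}

\begin{proof}
If $Y_1,\dots,Y_{K+B}$ are good, the first $\Y$-block is $Y_1\cdots Y_K$. We match $\mathbf x$ with this block. If $\mathbf x$ has no bad letter, it has length $K$, and Lemma~\ref{l:stretch} gives probability at least $\frac12$.

Otherwise $\mathbf x$ consists of $a\ge B$ good letters, an easy letter $x_p$, and $a'\ge B$ good letters. Match the first run with $b=K-1-a'$ good letters. By Observation~\ref{o:blocks}(ii), either $b=a$, or else $b=K-B-1$ and $0<a-b\le2B\le a/r$. In both cases $b\ge B$ and Lemma~\ref{l:stretch} applies.

Next match $x_p$ with the shortest possible word of $\tau\le w(x_p)\le H$ good letters. Such a word exists with probability at least
\[
s(x_p)-w(x_p)\eps\ge1/H-\eps\ge1/(2H).
\]
Finally, use Lemma~\ref{l:stretch} to match the last run with $a'+1-\tau$ good letters, followed by $B$ further good letters. This is allowed because $\tau\le H\le a'/r$. Exactly $K$ letters have been matched, and the probability of success is at least $1/(8H)$.
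\end{proof}

\begin{lemma}\label{l:faulty}
A pair of independent random blocks is faulty with probability at most $32K^4\eps^8$.
\end{lemma}

\begin{proof}
A light block has at most $2K$ letters, so we consider the first $2K$ letters of each sequence. We first estimate probabilities for unconditioned letters.

Two distinct cells differ in at least one coordinate, say in their $\Y$-letters. Conditioning on $\X$ and using II, both are traps with probability at most $\eps^8$. The total over all pairs of cells is at most $8K^4\eps^8$.

Now fix an easy letter with good neighbours, and let $w,s$ be its parameters. A window of $W$ letters of the other sequence contains at least $W/(4w)$ disjoint windows of length $w+2$. By III, each of these contains a gate with probability at least $(4/5)^2s$: read one letter for the exit, then the shortest partner, then one letter for the entrance. So the long window contains no gate with probability at most
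\[
\exp\Big(-\frac{4Ws}{25w}\Big)\le\exp\Big(-\frac{4W}{25H}\Big)\le\eps^8 .
\]
There are at most $8K^2$ choices of the letter and the window, counting both sequences. Finally, conditioning the first $B$ letters of both sequences to be good multiplies the total by at most $(1-2B\eps)^{-1}\le2$.
\end{proof}

By Lemma~\ref{l:faulty} and Markov's inequality, a block is light and bad with probability at most $32K^4\eps^8/\eps'^4$. By Lemma~\ref{l:light} and \eqref{e:C}, Case 3 contributes at most
\[
(8H)^m\cdot32\Lambda^4K^4\eps^4\le\eps'/3 .
\]
Adding the three cases proves I for blocks.

\section{Estimates for good blocks}\label{s:good}

\subsection{Traps and corners}

Estimate II for blocks holds by the definition of a good block.

For III, fix a good block $\mathbf x$. If $(\mathbf x,\mathbf Y)$ is not an entrance, then $\mathbf Y$ is bad, or the lower left cell is not an entrance, or the lower left $B\times B$ square contains a trap. By I for blocks, Observation~\ref{o:blocks}(i), and II and III for letters, this has probability at most
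\[
\eps'+\big(\tfrac15-2\eps\big)+2B^2\eps^4\le\tfrac15-\eps\le\tfrac15-2\eps' .
\]
The same argument applies to exits.

\subsection{Mappings of good segments}

It remains to prove IV for blocks, with $2r$ in place of $r$. Take two words of good blocks and a $(1/(2r))$-curve satisfying the hypotheses of IV. Let $u,v$ be the underlying words of letters. We work in $u\times v$, where the cells of the next level appear as rectangles that we call \emph{boxes}. A \emph{bad column} or \emph{bad row} is one belonging to a bad letter. Two bad columns are more than $2B$ apart, and the first and last $B$ columns are good. The same holds for rows.

Transfer the curve to $u\times v$ by stretching each block linearly. On a box of width $n$ and height $n'$, a slope $\kappa=dh/dt$ becomes $(\kappa+\theta)/(1+\kappa\theta)$, where $\theta=(n'-n)/(n'+n)$. By Observation~\ref{o:blocks}(ii), $|\theta|\le B/K=1/(6r)$, and the new slope has absolute value at most $|\kappa|+|\theta|$. We thus obtain a $(2/(3r))$-curve $h_0:[0,T]\to\mathbb R$ joining the corners of $u\times v$. No box within distance $K$ of it is faulty.

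We modify this curve twice, changing its slope by at most $1/(6r)$ each time. Call a point an \emph{obstacle} if it is the centre of a trap, or the centre of a cell lying in both a bad column and a bad row.

\begin{lemma}\label{l:avoid}
There is a $(1/(6r))$-Lipschitz function $f:[0,T]\to[0,10d]$ with $f(0)=f(T)=0$ such that the curve $h_1=h_0+f$ has distance at least $d$ from every obstacle.
\end{lemma}

\begin{proof}
For an obstacle $z$ put $g(z)=h(z)-h_0(t(z))$, and call $z$ \emph{near} if $|g(z)|\le B/4$. We need two facts about near obstacles.

First, the $t$-coordinates of any six of them span more than $B/2$. Indeed, a set of near obstacles whose $t$-coordinates span at most $B/2$ has diameter less than $2B$. It therefore includes at most one crossing of a bad column with a bad row. It also meets at most four boxes, and each of these contains at most one trap.

Second, each near obstacle has $B/2<t(z)<T-B/2$. The first box is an entrance, so $z$ lies outside $[0,B]^2$. Hence $B<t(z)+|h(z)|\le\frac43t(z)+B/4$, which gives the lower bound. The upper bound follows in the same way, since the last box is an exit.

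Start with $f=0$. As long as some near obstacle $z$ has $|f(t(z))-g(z)|<d$, \emph{use} $z$ by replacing $f$ with its maximum with the tent
\[
t\longmapsto P(z)-\frac{|t-t(z)|}{6r},\qquad P(z)=g(z)+d .
\]
From then on $f(t(z))\ge g(z)+d$. So no obstacle is used twice, and the procedure stops.

Just before $z$ is used, $P(z)<f(t(z))+2d$, and $f(t(z))$ is either zero or a value of an earlier tent. Tracing back, we find distinct used obstacles $z^1,\dots,z^n=z$ with
\[
P(z^1)\le2d,\qquad P(z^{l+1})\le P(z^l)+2d-\frac{|t(z^{l+1})-t(z^l)|}{6r}.
\]
Thus $P(z^l)\le10d$ for $l\le5$. Since $B/(12r)=10d$, the first fact gives $P(z^{l+5})\le P(z^l)$. So every tent has height at most $10d$, and by the second fact $f(0)=f(T)=0$.

When the procedure stops, $|h(z)-h_1(t(z))|\ge d$ for every near obstacle. The same holds for the other obstacles, because $B/4-10d\ge d$. As $h_1$ is $1$-Lipschitz, each obstacle is at distance at least $d$ from the curve.
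\end{proof}

The curve $h_1$ meets the centre line of each bad column and of each bad row exactly once. Let $c_1,\dots,c_n$ be these points in order, and let $c_0$ and $c_{n+1}$ be the two corners. Any two of these points are at distance at least $d$. For a point on a column and a point on a row, this holds because the centre of the corresponding crossing is an obstacle. In the other cases it follows from the spacing of the bad letters. Since $h_1$ is $\frac13$-Lipschitz, between consecutive points $t$ increases by at least $3d/4$, and each of $z_1,z_2$ increases by at least $d/2$.

Suppose that $c_l$ lies on the bad column of $x_p$. It lies in a box that is not faulty. Choose $W$ consecutive rows of this box that cover the height of $c_l$. Their letters contain a gate $y_q\cdots y_{q+b+1}$ for $x_p$. Put
\[
c_l^-=(p-1,q),\qquad c_l^+=(p,q+b).
\]
Both points are within distance $W$ of $c_l$. The two words spanned between $c_l^-$ and $c_l^+$ are related by $\into$. The cell ending at $c_l^-$ is an exit, and the cell starting at $c_l^+$ is an entrance. Define $c_l^\pm$ in the symmetric way for bad rows, and put $c_0^+=c_0$ and $c_{n+1}^-=c_{n+1}$.

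We check the hypotheses of IV for the rectangle with corners $c_l^+$ and $c_{l+1}^-$. Its corner cells are an entrance and an exit, by the choice of the gates and the assumption on the first and last boxes. Its sides have positive length because $d/2>2W$. The bad rows or columns belonging to $c_l$ and $c_{l+1}$ lie outside it by construction, and all the others lie outside it because $d/2>W+1$. So all its letters are good.

At each of its two corners $z$ we have $|h(z)-h_1(t(z))|\le W$. The $t$-coordinates of these corners differ by at least $3d/4-2W\ge12rW$. We can therefore add to $h_1$ an affine function, of slope at most $1/(6r)$ in absolute value and bounded by $W$ on this interval, to obtain a curve joining the two corners. Its Lipschitz constant is at most
\[
\frac2{3r}+\frac1{6r}+\frac1{6r}=\frac1r ,
\]
and its distance from every trap is at least $d-W-\frac12>r$. By IV for letters, the two words spanning this rectangle are related.

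Concatenating these rectangles with the gates gives $u\into v$. This proves IV for blocks and completes the proof of Theorem~\ref{t:rec}.\qed

\end{document}
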